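\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\cg}{\mathrm{RC}}
\newcommand{\baut}[1]{\mathrm{Aut}(\partial #1)}
\newcommand{\Lt}{\mathsf{L}}
\newcommand{\Rt}{\mathsf{R}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{theor}{Theorem}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{prp}[theor]{Proposition}

\title[Orbits of curves with any number of self-intersections]{Mapping class group orbits of curves\\with any number of self-intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate the number of mapping class group orbits of curves with $k$ self-intersections on a surface of signature $(g,n)$, uniformly in all three parameters. On a fixed surface this number is $e^{\pi\sqrt{2|\chi|k}}$ up to a polynomial factor, which closes the gap between the bounds of Aougab and Souto. For closed surfaces we find the asymptotics of its logarithm whenever $g+k\to\infty$.

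We also extend the asymptotic formula of Cahn, Fanoni and Petri to growing $k$, up to the scale at which it first fails. As a geometric consequence of the method, we answer a question of Parlier on geodesics with few self-intersections.

The main tool is an exact product formula for multicurves counted by self-intersection number.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_{g,n}$ be an oriented surface of genus $g$ with $n$ punctures, and write
$$x=|\chi(\Sigma_{g,n})|=2g-2+n\geq 1.$$
Let $N_{g,n}(k)$ be the number of mapping class group orbits of curves on $\Sigma_{g,n}$ with $k$ self-intersections. This number has mostly been studied at two extremes, which we recall first.

At one extreme $k$ is fixed and the surface grows. Let $N_{g,n}(k,h)$ count those orbits for which the least genus of a subsurface containing the curve is $h$. Cahn, Fanoni and Petri \cite{CFP} proved that, for fixed $k$ and $h$,
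\begin{equation}\label{eq_cfp}
N_{g,n}(k,h)\sim C_{k,h}\binom{g+k-3h+1}{k+1-2h}\binom{n+k+1-2h}{k+1-2h}
\end{equation}
as $g+n\to\infty$, where $C_{k,h}$ is a weighted count of ribbon graphs (see Section \ref{sec_gluing}). They remark that slowly growing $k$ can also be treated, but give no range.

At the other extreme the surface is fixed and $k$ grows. The first bounds are due to Sapir \cite{Sapir}. Aougab and Souto \cite{AS} showed that on a closed surface the number of orbits with at most $k$ self-intersections lies between
$$e^{(\pi\sqrt{2x}-o(1))\sqrt{k}}\quad\text{and}\quad e^{(4\sqrt{2x}+o(1))\sqrt{k}}.$$
(Their lower bound is stated in terms of the intersection form, which counts each double point twice.) Recently Parlier \cite{Parlier} bounded the number of geodesics of length at most $L$ with at most $k$ self-intersections by a polynomial in $L$ times $e^{2\pi\sqrt{xk}}$, with $x+1$ in place of $x$ for closed surfaces. He asked whether the remaining factor $\sqrt2$ between the upper and lower exponents can be removed. Between the two extremes, Mondal \cite{Mondal} enumerated the filling curve systems with $k=2g-1$.

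Our main result has no restriction on the relative sizes of $g$, $n$ and $k$.

\begin{theor}\label{thm_main}
The following estimates hold with absolute implied constants.
\begin{enumerate}
\item[(a)] Let $k\geq1$ and $\Lambda=\log\big((1+g/k)(1+n/k)\big)$. Then
$$\log N_{g,n}(k)=(k+1)\Lambda+\min\{k,2g\}\max\{\log k-\Lambda,0\}+O(k).$$
\item[(b)] Let $k\geq 2x$. Then
$$\log N_{g,n}(k)=\pi\sqrt{2xk}+2g\log x+O\big(x\log(k/x)\big).$$
\end{enumerate}
\end{theor}

In particular, the lower bound of Aougab and Souto has the correct exponent.

\begin{cor}\label{cor_fixed}
There is an absolute constant $C$ such that, for $k\geq 2x$,
$$k^{-Cx}e^{\pi\sqrt{2xk}}\leq N_{g,n}(k)\leq k^{Cx}e^{\pi\sqrt{2xk}}.$$
The same holds for the number of orbits with at most $k$ self-intersections.
\end{cor}

For closed surfaces, the error terms are of lower order everywhere.

\begin{cor}\label{cor_closed}
Let $g\geq2$ and $k\geq1$. As $g+k\to\infty$,
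$$\log N_{g,0}(k)\sim\begin{cases}(k+1)\log(g/k)&\text{if }k\leq\sqrt g,\\ k\log k&\text{if }\sqrt g\leq k\leq 2g,\\ 2g\log g+2\pi\sqrt{(g-1)k}&\text{if }k\geq 2g.\end{cases}$$
\end{cor}

When $k$ is small we can say more. The next result contains \eqref{eq_cfp}.

\begin{theor}\label{thm_range}
Fix $h$. Consider a sequence of triples $(g,n,k)$ with $g\geq h$, $k\geq\max\{1,2h-1\}$, $g+n\to\infty$ and $k^4=O((g+k)(n+k))$. Then
$$N_{g,n}(k,h)=(e^{\theta}+o(1))\,C_{k,h}\binom{g+k-3h+1}{k+1-2h}\binom{n+k+1-2h}{k+1-2h},$$
where $\theta=\dfrac{k^4g}{2(g+k)^2(n+k)}$.
\end{theor}

So on closed surfaces \eqref{eq_cfp} holds for $k=o(g^{1/3})$, and is off by the factor $e^{c/2}$ if $k^3/g\to c$.

Finally, we remove the factor $\sqrt2$ from Parlier's bound.

\begin{cor}\label{cor_geometry}
Let $X$ be a compact oriented hyperbolic surface with possibly empty geodesic boundary, and let $x=|\chi(X)|$. For $L\geq1$, the number of multicurves of length at most $L$ with at most $k$ self-intersections is at most $C_XL^{Cx}e^{\pi\sqrt{2xk}}$. Here $C$ is absolute and $C_X$ depends only on $X$.
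\end{cor}

We do not determine the power of $k$ in Corollary \ref{cor_fixed}, nor the term $O(k)$ in Theorem \ref{thm_main}(a). The latter involves the growth rate of the number of plane curves (see \cite{SZJ}). It can be as large as the main terms, for instance when $g=0$ and $k$ is comparable to $n$.

The proof of Theorem \ref{thm_main}(b) rests on Theorem \ref{thm_product}, a product formula for the multicurves with given normal coordinates. The closest earlier argument is Parlier's. He orders strands by their futures, as in the bijection of Gessel and Reutenauer \cite{GR}, and so encodes an oriented multicurve by $6x$ partitions. Our formula shows that unoriented multicurves are counted by the equivalent of $3x$ partitions. Related counts for one or two self-intersections appear in work of Erlandsson and Souto \cite{ES}, and the shape of the formula was suggested by Reineke's identities for quivers \cite{Reineke}. For Theorems \ref{thm_main}(a) and \ref{thm_range} we use the gluing method of \cite{CFP}.

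\section{Classical results and set up}

Below, $C$ and $c$ are positive absolute constants that may change from line to line. Note that $g\leq x$ and $n\leq 3x$.

\subsection{Curves on surfaces}
A \emph{curve} is an unoriented free homotopy class of non-contractible loops. Its self-intersection number is the least number of double points of a generic representative. Mapping classes preserve the orientation and may permute the punctures.

A \emph{multicurve} $\gamma$ is a finite multiset of primitive curves, which may be peripheral. Choose a hyperbolic metric in which the punctures are replaced by geodesic boundary components. Let $\iota(\gamma)$ be the number of $\pi_1$-orbits of unordered pairs of lifts of components of $\gamma$ with linked endpoints, counted with multiplicity. For a primitive curve $\alpha$ this is the self-intersection number, and $\alpha^j$ has $j^2\iota(\alpha)+j-1$ self-intersections.

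\begin{theor}[\cite{HS}, \cite{dGS}; see also \cite{CFP}, Section 2.1]\label{thm_moves}
A generic loop can be brought into minimal position by isotopies and Reidemeister moves, none of which increases the number of double points. Two minimal representatives of a curve are related by isotopies and third Reidemeister moves.
\end{theor}

Call a generic loop \emph{rigid} if no unpunctured disk in its complement is a monogon, a bigon, or a triangle with three distinct vertices. By Theorem \ref{thm_moves}, a rigid loop is in minimal position, and homotopic rigid loops are ambient isotopic.

\begin{theor}[\cite{Negami}; see \cite{HKMT}, Corollary 20]\label{thm_negami}
Let two graphs with $E_1$ and $E_2$ edges be embedded in $\Sigma_{g,0}$. Some homeomorphism moves the first so that it crosses the second at most $CgE_1E_2$ times.
\end{theor}

\subsection{Ribbon graphs}
Our ribbon graphs are connected, and we call their boundary components \emph{faces}. A ribbon graph with $E$ edges has at most $2E$ automorphisms. The following bound is standard.

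\begin{lemma}\label{lem_maps}
There are at most $C^EE^{2h}$ ribbon graphs of genus $h$ with $E$ edges.
\end{lemma}

\begin{proof}
Delete edges separating distinct faces until one face remains. The deleted edges are disjoint chords of this face, so they are recorded by a word of length $2E$ in three letters. What remains is a plane tree with $4h$ extra half-edges, recorded by a second such word of length at most $2E$, together with a pairing of these half-edges. There are at most $(4h)^{2h}\leq(2E)^{2h}$ pairings.
\end{proof}

\subsection{Ribbon graphs coming from curves}\label{sec_gluing}
The image of a generic loop with $k\geq1$ double points is a $4$-valent ribbon graph $\Gamma$. Let $\cg_h(k)$ be the set of such graphs of genus $h$. Each has $b=k+2-2h$ faces. Let $\baut{\Gamma}$ be the group of permutations of the faces induced by automorphisms, and set $C_{k,h}=\sum_{\Gamma\in\cg_h(k)}1/|\baut{\Gamma}|$.

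A \emph{gluing} of $\Gamma$ is a partition of its faces into $r$ parts, with a genus and a number of punctures for each part. The genera must sum to $g-h-b+r$ and the numbers of punctures to $n$. Attaching one connected surface to each part gives a loop on $\Sigma_{g,n}$. The number of gluings with $r$ parts is
\begin{equation}\label{eq_gluings}
A_r=S(b,r)\binom{g-h-b+2r-1}{r-1}\binom{n+r-1}{r-1}
\end{equation}
if $h+b-r\leq g$, and is $0$ otherwise. Here $S(b,r)$ is a Stirling number of the second kind.

As in \cite[Section 2.4]{CFP}, every orbit counted by $N_{g,n}(k,h)$ comes from a gluing of some $\Gamma\in\cg_h(k)$, and gluings related by $\baut{\Gamma}$ give the same orbit. Conversely, two gluings that produce rigid loops give the same orbit only if they are related by an isomorphism of ribbon graphs.

\subsection{Curves on trivalent ribbon graphs}
An ideal triangulation of $\Sigma_{g,n}$ is dual to a trivalent ribbon graph $\Gamma$ with $3x$ edges. \emph{Paths} in $\Gamma$ are always without backtracking, so curves correspond to closed paths. Let $\cP_i$ be the set of paths of length $i\geq1$ up to reversal. No path equals its reverse.

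For an oriented path $P$ and $X,Y\in\{\Lt,\Rt\}$, let $XP$ be the extension of $P$ by an edge arriving from the left or right side $X$. Let $PY$ be its extension by an edge leaving towards the side $Y$. A \emph{weight of order $i$} is a function $w:\cP_1\cup\dots\cup\cP_i\to\mathbb Z_{\geq0}$ such that
$$w(P)=w(P\Lt)+w(P\Rt)=w(\Lt P)+w(\Rt P)$$
whenever $P$ has length less than $i$.

A multicurve $\gamma$ defines a weight $w_\gamma$ of every order: $w_\gamma(P)$ is the number of occurrences of $P$ in $\gamma$, in either direction. Two lines in the universal cover of $\Gamma$ are linked exactly when they share a finite segment and exchange sides along it. This gives the classical formula (see \cite{BS,CL})
\begin{equation}\label{eq_linked}
\iota(\gamma)=\sum_{i\geq1}\sum_{P\in\cP_i}w_\gamma(\Lt P\Rt)\,w_\gamma(\Rt P\Lt).
\end{equation}
Each term is independent of the orientation of $P$.

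\section{Counting curves on a ribbon graph}

\subsection{A product formula}
Write $[j]!=\prod_{i=1}^j(1-q^i)/(1-q)$, and let $\binom{j}{i}_q$ be the corresponding binomial coefficient.

\begin{theor}\label{thm_product}
Let $w$ be a weight of order $2$ on a trivalent ribbon graph. Then
$$\sum_{\gamma}q^{\iota(\gamma)}=\frac{\prod_{P\in\cP_1}[w(P)]!}{\prod_{P\in\cP_2}[w(P)]!},$$
where the sum is over all multicurves $\gamma$ such that $w_\gamma$ extends $w$.
\end{theor}

\begin{proof}
For a weight $w$ of order $i+1$, put
$$F_i(w)=\prod_{P\in\cP_i}[w(P)]!\Big/\prod_{P\in\cP_{i+1}}[w(P)]!.$$
To extend $w$ to order $i+2$ is to choose, independently for each $P\in\cP_i$, a $2\times2$ matrix $(w(XPY))_{X,Y}$ with row sums $w(XP)$ and column sums $w(PY)$. Summing over these matrices, the $q$-Vandermonde identity \cite[Chapter 3]{Andrews} reads
$$[w(P)]!=\sum q^{w(\Lt P\Rt)w(\Rt P\Lt)}\,\frac{[w(\Lt P)]!\,[w(\Rt P)]!\,[w(P\Lt)]!\,[w(P\Rt)]!}{\prod_{X,Y}[w(XPY)]!}.$$
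Multiply over all $P\in\cP_i$. Each element of $\cP_{i+1}$ appears twice in the numerators, once for each of its ends. Each element of $\cP_{i+2}$ appears once in the denominators. Hence
\begin{equation}\label{eq_step}
F_i(w)=\sum_{w'}q^{\sum_{P\in\cP_i}w'(\Lt P\Rt)w'(\Rt P\Lt)}F_{i+1}(w'),
\end{equation}
where $w'$ runs over the extensions of $w$ to order $i+2$.

Let $D$ be the total weight of the edges, put $I=2D+1$, and consider any extension $w'$ of order $I+1$. The number of oriented paths of length $i$ with positive weight is non-decreasing in $i$ and at most $2D$. So it takes the same value at $i$ and $i+1$ for some $i\leq I$. Each path of length $i$ with positive weight then has exactly one extension of positive weight at each end, and the same follows for length $I$. In particular $F_I(w')=1$.

It also follows that shifting by one edge permutes the oriented paths of length $I$ with positive weight. Each cycle of this permutation has constant weight and spells a primitive closed path. Reversal matches the cycles in pairs, since no non-trivial element of a free group is conjugate to its inverse. Thus $w'$ comes from exactly one multicurve, and for this multicurve the terms of \eqref{eq_linked} with $i\geq I$ vanish. Applying \eqref{eq_step} for $i=1,\dots,I-1$ proves the theorem.
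\end{proof}

\begin{cor}\label{cor_upper}
Let $w$ be a weight of order $2$. Suppose that at most $6y$ oriented edges $e$ have both $w(e\Lt)>0$ and $w(e\Rt)>0$. Then at most $e^{\pi\sqrt{2yk}}$ multicurves with weight $w$ satisfy $\iota\leq k$. In particular, this applies with $y=x$ to every weight on a graph with $3x$ edges.
\end{cor}

\begin{proof}
We have $F_1(w)^2=\prod_e\binom{w(e)}{w(e\Lt)}_q$, where $e$ runs over the oriented edges. At most $6y$ factors differ from $1$. For $q=e^{-t}$ with $t>0$, each factor is at most $\prod_{i\geq1}(1-q^i)^{-1}\leq e^{\pi^2/(6t)}$. So the number in question is at most $q^{-k}F_1(w)\leq\exp(tk+\pi^2y/(2t))$. Now take the infimum over $t$.
\end{proof}

\subsection{Closed surfaces}
Simply puncturing a closed surface would replace $x$ by $x+1$. To avoid this loss we use a flat metric.

Take a pants decomposition of $\Sigma_{g,0}$, and a theta graph with edges of length $1$ as a spine of each pair of pants. The complement of the spines consists of $3g-3$ annuli, and we tile each by two unit squares. This gives a flat metric whose transition maps have the form $z\mapsto\pm z+z_0$ with $z_0\in\mathbb Z^2$. All $4g-4$ vertices have cone angle $3\pi$.

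\begin{prp}\label{prp_closed}
For $L\geq1$, at most $(CL)^{Cx}e^{\pi\sqrt{2xk}}$ multicurves on $\Sigma_{g,0}$ have flat length at most $L$ and $\iota\leq k$.
\end{prp}

\begin{proof}
Let $M=\lceil L\rceil$, $u=(1,M)$ and $v=(1,M+1)$. The triangulation of the plane with vertex set $\mathbb Z^2$ and edge vectors $\pm u,\pm v,\pm(u+v)$ is invariant under the transition maps. It therefore induces a triangulation of the surface by $6x$ triangles, with dual graph $\Gamma$.

Call the corner of a triangle opposite to the side $\pm(u+v)$ \emph{wide}. There are three wide corners at each vertex. A path in $\Gamma$ is \emph{legal} if it cuts off no wide corner. Put $K=\{su+tv:st\geq0\}$. A straight segment that cuts off a wide corner has its direction in $K$. So does a segment issuing from one of the other corners, or running along a side.

Represent each component of a multicurve $\gamma$ of length at most $L$ by a flat geodesic made of saddle connections. Non-zero integer vectors in $K$ are longer than $L$, so no saddle connection of $\gamma$ has its direction in $K$. Hence $\gamma$ enters and leaves each vertex through wide corners. These two corners are different, because a geodesic makes an angle of at least $\pi$ on both sides. Push $\gamma$ off the vertex, to the side not containing the third wide corner. The result is a legal multicurve $\gamma'$ on $\Gamma$, which determines $\gamma$.

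A saddle connection of length $l\geq1$ crosses $O(Ml)$ edges, so $\gamma'$ has length $O(L^2)$. Its weight of order $2$ can thus be chosen in $(CL)^{Cx}$ ways. Only one oriented edge entering each triangle has two legal continuations, so Corollary \ref{cor_upper} applies with $y=x$. It remains to show that $\iota(\gamma')$, computed in $\Gamma$, is at most $\iota(\gamma)$.

This is the usual index argument for train tracks. Lift $\Gamma$ to the universal cover of $\Sigma_{g,0}$, and consider a simple cycle with $t$ illegal turns that encloses $f\geq1$ faces. Let $V$ be the number of vertices inside the cycle, plus the number of vertices on it whose third edge points inwards. Euler's formula gives $V=2f-2$. Each face contains three illegal angles and each vertex has one, so $3f\leq V+t$. Hence $t\geq3$.

Consequently, lifts of legal paths are embedded, and any two meet in a connected set. A pair counted by \eqref{eq_linked} therefore gives two lifts whose intersection is exactly a lift of $P$, and which exchange sides there. They have no common endpoint at infinity, since otherwise a deck transformation would preserve both and their intersection would be infinite. So their endpoints are linked. Different pairs give different orbits, as the lift of $P$ is recovered as the intersection.
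\end{proof}

\subsection{From multicurves to curves}
For the lower bound we must turn a multicurve into a single curve, while adding few self-intersections and losing little information.

\begin{prp}\label{prp_merge}
There is an absolute integer $C_1$ with the following property. Let $\Gamma$ be a trivalent ribbon graph with $3x$ edges that has a loop $\lambda$ bounding a face, and let $s,k\geq1$. To each multicurve $\gamma$ with all edge weights $2s$ and $\iota(\gamma)\leq k-C_1xs$ one can assign a primitive closed path $W$ such that:
\begin{enumerate}
\item[(i)] $\iota(W)=k$, and $W$ has length at most $2k$;
\item[(ii)] $W$ contains every path of length three;
\item[(iii)] each curve $W$ is assigned to at most $4k\binom{2k+3x+1}{3x+1}$ multicurves.
\end{enumerate}
\end{prp}

\begin{proof}
\emph{Construction.} Orient and order the edges $e_1,\dots,e_{3x}$. Assign each component of $\gamma$ to the first edge $e_i$ that it uses, and orient it so that it passes through $e_i$ positively. Call the resulting oriented multicurve $\vec\gamma$.

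A component assigned to $e_i$ is a primitive cyclic word whose letters are the first-return paths from the oriented edge $e_i$ to itself. Order these letters lexicographically by their sequences of turns; no such sequence is a prefix of another. Cut the component so that it becomes a Lyndon word, that is, the least of its rotations. List the words assigned to $e_i$ as $l_1\geq\dots\geq l_r$, and put $U_i=l_1\cdots l_r$. Every word factors uniquely as a non-increasing product of Lyndon words \cite[Theorem 5.1.5]{Lothaire}, so the based paths $U_i$ determine $\gamma$. We also use the standard fact that Lyndon words with $l\geq l'$ satisfy $l^\infty\geq l'^\infty$.

Fix a closed path $\beta$ containing each oriented path of length three exactly once. It exists because the directed graph whose vertices are the oriented paths of length two, and whose arcs are those of length three, is connected and has all in- and out-degrees equal to $2$. In the first copy of $\beta$ in $\beta^3$, insert each $U_i$ just before an occurrence of $e_i$, and insert $\lambda^m$ just before an occurrence of $\lambda$. We use distinct places, depending only on $\Gamma$. The result $W_m$ is a closed path without backtracking that satisfies (ii). Put $m_0=2s+25$.

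\smallskip
\emph{Claim 1: $\iota(W_{m_0})\leq\iota(\gamma)+O(xs)$.}
Take a separate band for every oriented edge, and join each band to its two successors, respecting left and right. Any collection of oriented closed paths can be drawn along these bands. Let $J$ be the number of pairs consisting of an occurrence of $\Lt P\Rt$ and an occurrence of $\Rt P\Lt$, where now $P$ is oriented and only occurrences in the given direction count. Every drawing has at least $J$ crossings, and $J(\vec\gamma\cup\vec\gamma^{-1})=2\iota(\gamma)$ by \eqref{eq_linked}.

If the closed paths are primitive, there is a drawing with exactly $J$ crossings. Indeed, order the strands in the middle of each band lexicographically by their future turns, keeping copies of the same path parallel. Two strands then need to cross only when they enter a band from opposite sides and their futures are in the opposite order. These are the pairs counted by $J$. The same works with pasts in place of futures. A $j$-th power can be drawn as $j$ parallel copies of its root, joined up with $j-1$ further crossings.

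Draw $\vec\gamma\cup\vec\gamma^{-1}$ ordered by futures. Each band contains $2s$ strands. In the band of $e_i$, the starting points of $l_1,\dots,l_r$ occur in monotone order. To form $U_i$ we send each of these strands to the position of the next, and the last to the position of the first. This permutation has at most $4s$ inversions. Writing $U$ for the collection of the $U_i$, we get
$$J(U\cup\vec\gamma^{-1})\leq2\iota(\gamma)+12xs.$$
Now redraw $U\cup\vec\gamma^{-1}$ ordered by pasts. The pasts in $\vec\gamma^{-1}$ mirror the futures in $\vec\gamma$, so the cut points on $\vec\gamma^{-1}$ are in monotone order. The mirrored reconnections therefore give a drawing of $U\cup U^{-1}$ with $2\iota(\gamma)+O(xs)$ crossings.

Add $\beta^{3}$ and $\beta^{-3}$. They have boundedly many strands in each band, so this costs $O(xs)$ crossings. Add $\lambda^{m_0}$ and $\lambda^{-m_0}$ along the outer sides of their bands, which costs $O(s)$. Each of the $O(x)$ insertions reconnects two strands in a band containing $O(s)$ strands, and so costs $O(s)$. We obtain a drawing of $W_{m_0}\cup W_{m_0}^{-1}$ with $2\iota(\gamma)+O(xs)$ crossings, which proves the claim.

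\smallskip
\emph{Claim 2: $\iota(W_{m+1})=\iota(W_m)+1$ for $m\geq m_0$.}
A \emph{run} is a maximal subpath of the form $\lambda^{\pm j}$. The run of $W_m$ containing the inserted loops has some length $d\geq2s+26$, and all other runs have length at most $2s+24$. In particular $W_m$ is primitive. We compare the terms of \eqref{eq_linked} for $W_m$ and $W_{m+1}$.

If $P=\lambda^j$, the term is the square of the number of runs of length greater than $j$. It changes only for $j=d$, where it goes from $0$ to $1$.

Suppose that $P$ is not a power of $\lambda$. If neither $\Lt P\Rt$ nor $\Rt P\Lt$ contains $\lambda^{\pm d}$, then lengthening the long run does not change their numbers of occurrences. Otherwise $P$ contains $\lambda^{\pm(d-1)}$ next to an edge other than $\lambda$. Then $P$ occurs at most once in each of $W_m$ and $W_{m+1}$, so the term vanishes for both. This proves the claim.

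\smallskip
If $C_1$ is large enough, the two claims give an $m\leq m_0+k$ with $\iota(W_m)=k$. The length of $W=W_m$ is $6xs+72x+m\leq2k$. Finally, the $U_i$ are recovered from $W$ by choosing a direction, a starting point and the lengths of the $3x+1$ insertions. This gives (iii).
\end{proof}

The next lemma limits the number of graphs on which such a curve can be short.

\begin{lemma}\label{lem_shear}
Let $W$ be a closed path in $\Gamma$ containing every path of length three. Then $W$ fills. Moreover, at most $2^{3x}\binom{D+3x}{3x}$ isotopy classes of ideal triangulations can be made to meet $W$ in at most $D$ points.
\end{lemma}

\begin{proof}
A non-peripheral closed path turns both left and right. So it contains $\Lt e\Rt$ or $\Rt e\Lt$ for some edge $e$, and is linked with $W$. Thus $W$ fills.

Let $T$ be a triangulation as in the statement. Make the ends of its arcs spiral around the boundary components, all in the same sense and away from $W$. We get bi-infinite paths in $\Gamma$ without crossings, so for each $e$ at most one of $\Lt e\Rt$ and $\Rt e\Lt$ occurs in them. Let $z_e$ be the number of occurrences of the first minus that of the second. Each such occurrence forces its own crossing with $W$, so $\sum_e|z_e|\leq D$.

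The $z_e$ are Thurston's shear coordinates (see \cite{FG}), and they determine $T$. To see this, consider a side of a triangle dual to $\Gamma$. Number the strands crossing it outwards from the gap between those that turn left and those that turn right. A strand keeps its number while it crosses the triangle. The two gaps on the arc dual to $e$ are $|z_e|$ strands apart, in the direction given by the sign of $z_e$. So $z$ determines the itinerary of every strand lying between two gaps. Each of our paths lies between two gaps somewhere, since its ends turn in opposite directions when it is read from one end to the other. Counting the vectors $z$ finishes the proof.
\end{proof}

\section{The main theorem}

\subsection{Few self-intersections}

\begin{proof}[Proof of Theorem \ref{thm_main}(a)]
Put $\mu=\min\{k,2g\}$.

\emph{Upper bound.} We have $S(b,r)\leq\binom br r^{b-r}\leq C^kk^{b-r}$. Also, for $i\leq k+1$,
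$$\binom{s+i}{i}\leq(1+s/k)^i\,\frac{(2k)^i}{i!}\leq e^{2k}(1+s/k)^i.$$
Let $j=2h+b-r=k+2-r$. If $A_r\neq0$, then $0\leq j\leq\min\{k+1,2g\}$. By Lemma \ref{lem_maps} and \eqref{eq_gluings},
$$|\cg_h(k)|\,A_r\leq C^kk^je^{(k+1-j)\Lambda}.$$
Maximizing over $j$ and summing over the $O(k^2)$ pairs $(h,r)$ gives the upper bound.

\emph{First lower bound.} Adding a curl to an edge of a ribbon graph preserves the genus and creates a monogon. Adding a curl inside this monogon, and repeating, gives \emph{nested} curls. Each face between nested curls has either four corners, or three corners at two vertices. Capping these faces by disks therefore does not destroy rigidity. In particular, a circle with $k$ nested curls gives a rigid loop in an essential pair of pants, so $N_{g,n}(k)\geq1$.

We claim that $\log N_{g,n}(k)\geq(k+1)\Lambda-O(k)$. This is now clear if $\max\{g,n\}<2(k+2)$. Otherwise, fix a graph in $\cg_0(k)$ and take gluings with $r=k+2$. Give every face at least one handle if $g\geq n$, and at least one puncture if $g<n$. These loops are rigid. Since $\binom{s+i}{i}\geq(1+s/i)^i$, there are at least $C^{-k}e^{(k+1)\Lambda}$ such gluings, and at most $4k$ of them give the same orbit.

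\emph{Second lower bound.} It remains to show, when $\Lambda<\log k$, that
\begin{equation}\label{eq_second}
\log N_{g,n}(k)\geq\mu\log k+(k-\mu)\Lambda-O(k).
\end{equation}
Let $B=\lceil C_2k/\log k\rceil$ for a large absolute constant $C_2$, and let $k_0=\mu-B-2$. We may assume that $k$ is large and $k_0\geq B$, as otherwise \eqref{eq_second} follows from the first lower bound.

Every pairing of $2k_0$ points on a circle is realized by a generic loop on some surface. So at least $(2k_0-1)!!/(4k_0)\geq C^{-k_0}k_0^{k_0}$ ribbon graphs come from loops with $k_0$ double points. By Lemma \ref{lem_maps}, at most $C^{k_0}k_0^{k_0-B}$ of them have more than $B$ faces. Since $k_0^B\geq e^{C_2k_0}$, for $C_2$ large at least half of them have at most $B$ faces. This leaves at least $k^\mu e^{-O(k)}$ graphs.

Take one of these, of genus $h_0$ with $b_0\leq B$ faces. Put $u=k-k_0-1$ if $n\geq2k$, and $u=0$ otherwise. Add $u$ separate curls and then $k-k_0-u$ nested ones. Cap the faces between nested curls by disks, and cap each separate curl by a disk with at least one puncture. Attach a single connected surface to the $b_0$ old faces and the innermost curl. This is possible because
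$$h_0+b_0=(k_0+2+b_0)/2\leq g.$$
The resulting loop is rigid, and the punctures can be distributed in $\binom nu$ ways.

If $n\geq 2k$, then $\binom nu\geq(n/k)^{k-\mu}$. Also, $k>\mu$ implies $g<k$. So in all cases $\log\binom nu\geq(k-\mu)\Lambda-O(k)$. An orbit arises at most $2^k\cdot4k$ times, since our choices are recovered up to an automorphism from the set of added vertices. This proves \eqref{eq_second}.
\end{proof}

\subsection{Many self-intersections: the upper bound}
We need triangulations whose arcs meet a given curve rarely. A few extra punctures make this possible.

\begin{lemma}\label{lem_triang}
Let $a$ be a generic loop on $\Sigma_{g,n}$ with at most $k$ double points, where $k\geq x$, and let $\rho\geq1$ be an integer. After adding $p\leq4k/\rho+1$ punctures off $a$, there is an ideal triangulation each of whose arcs meets $a$ at most $C\rho$ times. If $n\geq1$ and $\rho=k$, one can take $p=0$.
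\end{lemma}

\begin{proof}
Take as vertices the punctures and the double points of $a$ (or one point of $a$, if it is simple). There are at most $4k$ vertices. Add edges to $a$ to get a cell decomposition of the closed surface in which every face has at most three sides. After a small isotopy fixing the punctures, the vertices are off $a$ and each edge meets $a$ a bounded number of times.

Choose a maximal set of vertices at pairwise distance greater than $2\rho$ in the $1$-skeleton. The balls of radius $\rho$ around them are disjoint, so there are at most $4k/\rho+1$ of them. Declare these vertices to be punctures. There is a spanning forest of depth at most $2\rho$ with exactly one puncture in each tree, as its root. If $n\geq1$, there is such a forest of depth at most $4k$ without extra punctures.

Contract each tree to its root. The other edges become disjoint arcs between punctures, each meeting $a$ at most $C\rho$ times, and the faces still have at most three sides. As long as some face has fewer than three sides, delete an edge separating it from another face. Such an edge exists, because the surface is not a sphere with at most two punctures. The merged face again has at most three sides, so we end with a triangulation.
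\end{proof}

\begin{prp}\label{prp_upper}
For $k\geq2x$, the number of orbits of curves with at most $k$ self-intersections is at most $x^{2g}(k/x)^{Cx}e^{\pi\sqrt{2xk}}$.
\end{prp}

\begin{proof}
Such a curve is a power, with exponent at most $k+1$, of a primitive curve with $\iota\leq k$. Since $k+1\leq(k/x)^{Cx}$, it suffices to count primitive curves.

Apply Lemma \ref{lem_triang} and put $y=x+p$. The orbit is determined by $p$, the dual ribbon graph, the set of extra punctures, a weight of order $2$, and a curve with this weight and $\iota\leq k$. By Lemma \ref{lem_maps} and Corollary \ref{cor_upper}, for each $p$ there are at most
\begin{equation}\label{eq_choices}
C^yy^{2g}(C\rho)^{6y}e^{\pi\sqrt{2yk}}
\end{equation}
possibilities. If $k\leq x^3$, take $\rho=\lceil(k/x)^{3/2}\rceil$. Then $p\leq4x\sqrt{x/k}+1$, so $y=O(x)$ and
$$\sqrt{yk}-\sqrt{xk}\leq\tfrac12p\sqrt{k/x}\leq3x.$$
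The required bound follows from \eqref{eq_choices}.

If $k>x^3$, then $\log k=O(\log(k/x))$. For $n\geq1$ we use \eqref{eq_choices} with $\rho=k$ and $p=0$. For $n=0$ we apply Theorem \ref{thm_negami} to a minimal representative and the square tiling. A homeomorphism then takes the curve to one of flat length $O(g^2k)=O(k^2)$, and we conclude by Proposition \ref{prp_closed}. That this homeomorphism may reverse the orientation costs a factor $2$.
\end{proof}

\subsection{Many self-intersections: the lower bound}

\begin{prp}\label{prp_lower}
There is an absolute constant $C_0$ such that, for $k\geq C_0x$,
$$N_{g,n}(k)\geq x^{2g}(k/x)^{-Cx}e^{\pi\sqrt{2xk}}.$$
\end{prp}

\begin{proof}
It suffices to prove this bound for $n\geq2$, counting only filling curves. Indeed, if $n\leq1$, cut along a non-separating simple closed curve. This gives $\Sigma_{g-1,n+2}$, which has the same $x$. A mapping class relating two curves that fill this subsurface must preserve the subsurface. So distinct orbits of filling curves stay distinct in $\Sigma_{g,n}$, and the lost factor $x^2$ is absorbed by $(k/x)^{Cx}$.

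\emph{The graphs.} For $g\geq1$, there are $2(6g-3)!/(12^gg!\,(3g-2)!)$ rooted trivalent ribbon graphs of genus $g$ with one face \cite{WL}. To each graph attach $n-1$ new edges, each ending in a loop that bounds a face. The original graph can be recovered from the result. As $(x/g)^{2g}\leq e^{2x}$, we get at least $C^{-x}x^{2g}$ trivalent graphs of signature $(g,n)$ with a loop bounding a face. For $g=0$ a single graph suffices, and we take a tree with a loop at each of its $n-1$ leaves.

\emph{The multicurves.} Let
$$s=\big\lceil4\sqrt{k/x}\,\log(k/x)\big\rceil,\qquad j=\lfloor k/(3x)\rfloor-C_1s.$$
If $C_0$ is large, then $j\geq k/(4x)$. Give every path of length two the weight $s$, so that every edge has weight $2s$. The right-hand side in Theorem \ref{thm_product} is then $\binom{2s}{s}_q^{3x}$. The coefficient of $q^j$ in $\binom{2s}{s}_q$ counts the partitions of $j$ that fit in an $s\times s$ box.

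The partition function satisfies $c\,j^{-1}e^{\pi\sqrt{2j/3}}\leq p(j)\leq e^{\pi\sqrt{2j/3}}$ (see \cite{Andrews}). By conjugation, the number of partitions of $j$ that do not fit in the box is at most
$$2\sum_{i>s}p(j-i)\leq2j\,e^{\pi\sqrt{2j/3}-\pi s/\sqrt{6j}}\leq2j^{-4}e^{\pi\sqrt{2j/3}}.$$
So at least half of them fit. Since $\sqrt j=\sqrt{k/(3x)}-O(\log(k/x))$, each graph carries at least
$$(p(j)/2)^{3x}\geq(k/x)^{-Cx}e^{\pi\sqrt{2xk}}$$
multicurves with this weight and with $\iota=3xj\leq k-C_1xs$.

\emph{The orbits.} Proposition \ref{prp_merge} turns each pair (graph, multicurve) into a curve $W$ with exactly $k$ self-intersections, and $W$ fills by Lemma \ref{lem_shear}. Fix one such $W$. Any pair giving the same orbit yields an ideal triangulation that meets $W$ in at most $2k$ points. By Lemma \ref{lem_shear} there are at most $(k/x)^{Cx}$ such triangulations. Each determines the graph, and determines the closed path up to one of at most $6x$ automorphisms. By Proposition \ref{prp_merge}(iii), this path comes from at most $(k/x)^{Cx}$ multicurves. Dividing the number of pairs by these multiplicities proves the proposition.
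\end{proof}

\subsection{Counting orbits}

\begin{proof}[Proof of Theorem \ref{thm_main}(b)]
For $k\geq C_0x$, combine Propositions \ref{prp_upper} and \ref{prp_lower}. For $2x\leq k\leq C_0x$ we have $\Lambda=O(1)$ and $2g\leq k$. Part (a) then gives $\log N_{g,n}(k)=2g\log x+O(x)$, which is the claim in this range.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor_fixed} and \ref{cor_closed}]
The first follows from part (b) and Proposition \ref{prp_upper}, because $2g\log x\leq2x\log k$.

For the second, let $n=0$. If $k\leq\sqrt g$, then $\Lambda\geq\log k$, and part (a) gives $(k+1)\log(g/k)+O(k)$. If $\sqrt g\leq k\leq2x$, then $\Lambda\leq\log(k+1)$, and it gives $\min\{k,2g\}\log k+O(k)$. For $k\geq2x$ use part (b), noting that $\log(k/x)=o\big(\log x+\sqrt{k/x}\big)$ as $g+k\to\infty$.
\end{proof}

\subsection{The range of the asymptotic formula}

\begin{proof}[Proof of Theorem \ref{thm_range}]
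In this proof, implied constants may depend on $h$ and on the sequence. Put $b=k+2-2h$, $G=g-h$ and $\eta=b^2/((G+b)(n+b))$. Passing to subsequences, we may assume that $b$ is bounded or tends to infinity. In both cases $b^2\eta=O(1)$ and $k\eta\to0$. The product of binomial coefficients in the theorem is $A_b$.

Let $B_t=\binom{G+b-1-t}{G}\binom{n+b-1-t}{n}$ for $0\leq t<b$, and $B_b=0$. Then
\begin{equation}\label{eq_dominate}
A_{b-t}\leq S(b,b-t)B_t,\qquad B_t\leq\eta^tA_b,\qquad S(b,b-t)\leq(b^2/2)^t/t!.
\end{equation}
The last bound holds because a partition is determined by the $t$ pairs that join the least element of each part to its other elements.

Let $A=\sum_rA_r$ be the total number of gluings. We claim that $A=(e^\theta+o(1))A_b$. If $b$ is bounded, then $\eta\to0$ and $\theta\to0$, and this follows from \eqref{eq_dominate}. Suppose that $b\to\infty$. For fixed $t$ we have $S(b,b-t)\sim(b^2/2)^t/t!$. Writing $(\cdot)_t$ for a falling factorial,
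$$\frac{A_{b-t}}{A_b}=S(b,b-t)\,\frac{(b-1)_t\,(G)_t}{(G+b-1)_{2t}}\,\frac{(b-1)_t}{(n+b-1)_t}=\frac{\theta^t}{t!}+o(1).$$
The claim follows by dominated convergence, using \eqref{eq_dominate}.

Now fix a face $f$, or two distinct faces $f$ and $f'$, and consider the gluings in which:
\begin{enumerate}
\item $f$ is capped by an unpunctured disk;
\item $f$ and $f'$ lie in different parts with the same genus and number of punctures;
\item $f$ and $f'$ lie in the same part.
\end{enumerate}
In the first two cases, given a partition into $b-t$ parts, the gluing is determined by distributing genus and punctures over $b-t-1$ boxes. (If $b=1$, the first case does not occur once $g+n$ is large.) In the third case, there are $S(b-1,b-t-1)\leq S(b,b-t)$ partitions into $b-t-1$ parts. So each case contains at most
$$\sum_tS(b,b-t)B_{t+1}=O(\eta A_b)$$
gluings.

Let $\Gamma\in\cg_h(k)$. All but $O(b\eta A_b)$ of its gluings attach no unpunctured disk, and hence give rigid loops. So $\Gamma$ contributes at least $(A-o(A_b))/|\baut{\Gamma}|$ orbits, and these are distinct for distinct $\Gamma$.

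On the other hand, a non-trivial element of $\baut{\Gamma}$ moves some face $f$ to a face $f'\neq f$. It can therefore only fix gluings of the second or third kind. There are at most $4k$ such elements, so by Burnside's lemma $\Gamma$ contributes at most $(A+O(k\eta A_b))/|\baut{\Gamma}|$ orbits. Both estimates are uniform in $\Gamma$, and summing over $\Gamma$ proves the theorem.
\end{proof}

\section{Geometric consequences}

\begin{proof}[Proof of Corollary \ref{cor_geometry}]
If $X$ is closed, the flat length of a curve is at most a constant times its hyperbolic length, and Proposition \ref{prp_closed} applies. Otherwise, fix a trivalent spine of $X$. A multicurve of hyperbolic length at most $L$ has length $O_X(L)$ in the spine, so there are $O_X(L^{6x})$ possible weights of order $2$. Apply Corollary \ref{cor_upper} to each of them.
\end{proof}

Following work of Torkaman \cite{Torkaman}, Parlier \cite{Parlier} considers the exponential growth rate $h_X(\varepsilon)$, as $L\to\infty$, of the number of multicurves of length at most $L$ with at most $\varepsilon L^2$ self-intersections. He proves that $\liminf_{\varepsilon\to0}h_X(\varepsilon)/\sqrt\varepsilon\geq\pi\sqrt{2x}$, and asks whether this value is the limit.

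His multicurves are oriented and have distinct components. Such a multicurve has $o(L)$ components, so the orientations do not affect the growth rate. Corollary \ref{cor_geometry} thus gives $h_X(\varepsilon)\leq\pi\sqrt{2x\varepsilon}$ for every $\varepsilon>0$, and therefore
$$\lim_{\varepsilon\to0}\frac{h_X(\varepsilon)}{\sqrt\varepsilon}=\pi\sqrt{2|\chi(X)|}.$$

\end{document}
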